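\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vn}{\mathbf{n}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}
\title{On Corotational Viscoelasticity with Unbounded Stress}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The global weak solutions of the corotational Oldroyd-B model, in the
class of Lions and Masmoudi, are shown to be non-unique in the plane and
on the two- and three-dimensional tori. With no external force, a fluid
at rest can start to move at any prescribed time, although its stress
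lies in every $L^p$, $p<\infty$, and the energy equality holds. The
growth of the $L^p$ norms of the stress at which a state of rest can lose
uniqueness is determined exactly. The proofs separate the rotation of the
stress from its remaining part and follow the rotation angle through
infinitely many thin layers.
\end{abstract}

\section{Introduction}

A polymeric liquid remembers how it has been deformed, so a sample at
rest may still carry stress. We begin with the kinematics needed to
describe this memory. Let $\Omega$ be $\RR^d$ or
$\TT^d=(\RR/2\pi\mathbb{Z})^d$, $d=2,3$. For a velocity field $u(t,x)$ we
write $(\nabla u)_{ij}=\partial_ju_i$ and
\[
D=\tfrac12(\nabla u+\nabla u^T),\qquad W=\tfrac12(\nabla u-\nabla u^T).
\]
The position $X(t,\alpha)$ of the particle $\alpha$, and the rotation
$R(t,\alpha)$ of a frame spinning with it, are determined by
\begin{equation}\label{kin}
X_t=u(t,X),\quad X(0,\alpha)=\alpha,\qquad
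R_t=W(t,X)R,\quad R(0,\alpha)=I .
\end{equation}

If the symmetric elastic stress $\tau$ obeys Maxwell's law in this frame,
one obtains the corotational Oldroyd-B model
\begin{equation}\label{ob}
\begin{cases}
\nabla\cdot u=0,\\
u_t+u\cdot\nabla u+\nabla P=\mu\Delta u+\nabla\cdot\tau,\\
\tau_t+u\cdot\nabla\tau+\tau W-W\tau+a\tau=2bD,
\end{cases}
\end{equation}
with pressure $P$, viscosity $\mu>0$, relaxation rate $a\ge0$ and elastic
modulus $b\ge0$. Let $\|\cdot\|$ denote the $L^2(\Omega)$ norm. A
\emph{weak solution} with data $(u_0,\tau_0)\in L^2$ is a distributional
solution of the initial value problem such that, for all $T>0$,
\[
u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1),\qquad \tau\in C([0,T];L^2),
\]
and such that, for almost every $t$,
\begin{equation}\label{en}
\frac12\|u(t)\|^2+\mu\int_0^t\|\nabla u\|^2ds
\le\frac12\|u_0\|^2-\int_0^t\!\!\int_\Omega\tau:\nabla u\,dx\,ds .
\end{equation}
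For $b>0$, the $L^2$ balance for $\tau$ turns \eqref{en} into the usual
inequality for the total energy $\frac12\|u\|^2+\frac1{4b}\|\tau\|^2$.

Lions and Masmoudi \cite{LM} constructed global weak solutions of
\eqref{ob} for large data in two and three dimensions (see also Bejaoui
and Majdoub \cite{BM}). Uniqueness is known for more regular solutions:
see Guillop\'e and Saut \cite{GS1} for Sobolev spaces, Chemin and
Masmoudi \cite{CM} for critical Besov spaces, and Constantin \cite{Co}
for H\"older spaces. The stress is bounded and continuous in all three
settings. Whether the weak solutions are unique has remained open, even
in two dimensions, where Leray solutions of the Navier--Stokes equations
are unique. The question is recalled as open in the recent paper
\cite{WZZ}.

Our starting point is the work of Lei \cite{Lei} on Hookean materials
with small strain, which continues Lei, Liu and Zhou \cite{LLZ}. There
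the rotation is split off from the deformation, and its angle $\theta$,
which may be large, is kept as an unknown. Since $\theta$ is driven by
the vorticity, it can be combined with the velocity into a parabolic
variable. Up to this variable, the gradient of the angle is simply
damped.

We apply this idea to \eqref{ob}. For flows along parallel lines or
concentric circles, and with $\mu=1$, it leads to the exact model
\begin{equation}\label{model}
\begin{cases}
\theta=h+q,\\
h_t=F[\theta]:=A(y)e^{-at}\sin\theta-G[\theta],\\
q_t-\cL q=-F[\theta],\\
h|_{t=0}=q|_{t=0}=0 .
\end{cases}
\end{equation}
Here $y$ labels the streamlines, $2A$ is the initial tension along them,
$\cL$ is a one-dimensional diffusion operator, and $G$ is a bounded term
which contains the damping just mentioned. A large tension reverses the
sign of that damping. A thin layer with large $A$ then flips after a
tiny push, and in doing so it pushes its neighbours through $q$. We show
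that a sequence of such flips can arrive from infinitely thin layers in
an arbitrarily short time. This answers the uniqueness question in the
negative. The construction works under a bound
$\|\tau_0\|_{L^p}\le C\Theta(p)$ whenever
$\int^\infty dp/\Theta(p)<\infty$. We also prove that when the integral
diverges, a state of rest is unique among all weak solutions, with no
symmetry assumption and no continuity of the stress.

Several other works are related to ours. The instability caused by large
normal stresses is classical; see Joseph, Renardy and Saut \cite{JRS}.
Shear flows with bounded stress were analysed in \cite{GS2,MNP}. The
unknowns $h,q$ are close to those of Andrews \cite{An} and Pego \cite{Pe}
in one-dimensional viscoelasticity. Chains of scales, each exciting the
next, were used by C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} for blow-up
and by Coiculescu and Palasek \cite{CP} for non-uniqueness, in other
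equations and with other mechanisms. Integral conditions on the growth of
$L^p$ norms go back to Yudovich \cite{Yu}. Non-uniqueness was proved for
forced three-dimensional Navier--Stokes flows in \cite{ABC} and for
hyper-viscous compressible Oldroyd-type models in \cite{LQZZ}.
Ill-posedness in $L^\infty$, in the sense of growth of norms, is due to
Elgindi and Masmoudi \cite{EM}.

In section 2 we derive \eqref{model} and state the two main theorems.
Section 3 collects the structural facts on which they rest.
Non-uniqueness is proved in section 4 and uniqueness in section 5.

\section{Derivation of the Rotation Angle Model}

The substitution $u=\mu\tilde u(\mu t,x)$,
$\tau=\mu^2\tilde\tau(\mu t,x)$ replaces $(\mu,a,b)$ by
$(1,a/\mu,b/\mu^2)$. We therefore take $\mu=1$ in all computations.

By \eqref{kin}, the last equation of \eqref{ob} reads
$(\partial_t+a)(R^T\tau R)=2bR^TDR$ along trajectories. Hence
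\begin{equation}\label{split}
\tau(t,X)=e^{-at}R\tau_0R^T
+2bR(t)\Big(\int_0^te^{-a(t-s)}(R^TDR)(s)\,ds\Big)R(t)^T .
\end{equation}
The initial stress only rotates and relaxes. The other term is controlled
by the rate of strain.

For laminar flows the rotation is described by a single angle. We treat
two geometries together:
\[
\begin{array}{llll}
\Omega=\TT^d: & y=x_2, & \vn=e_2,\ \ve=e_1, & \cL=\partial_y^2,\\[1mm]
\Omega=\RR^2: & y=|x|, & \vn=x/|x|,\ \ve=(-x_2,x_1)/|x|, &
\cL=\partial_y^2+\frac1y\partial_y-\frac4{y^2}.
\end{array}
\]
Functions of $y$ are identified with functions on $\Omega$. Put
\[
S=\ve\otimes\vn+\vn\otimes\ve,\quad
N=\ve\otimes\ve-\vn\otimes\vn,\quad
J=\ve\otimes\vn-\vn\otimes\ve .
\]
For the data $u_0=0$, $\tau_0=2A(y)\,\ve\otimes\ve$ we look for a
solution of the form
\begin{equation}\label{ansatz}
u=v(t,y)\ve,\qquad
\tau=z(t,y)N+f(t,y)S+Ae^{-at}(\ve\otimes\ve+\vn\otimes\vn).
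\end{equation}
Let $\omega=0$ on the torus and $\omega=v/y$ in the plane, and let
$\gamma=v_y-\omega$ be the shear rate. Then
\begin{equation}\label{frame}
D=\frac\gamma2S,\qquad W=\Big(\frac\gamma2+\omega\Big)J,\qquad
u\cdot\nabla\tau=\omega(J\tau-\tau J).
\end{equation}
Since $JN-NJ=-2S$ and $JS-SJ=2N$, the stress equation becomes, for
$Z=z+if$,
\begin{equation}\label{Zode}
Z_t+aZ=-i\gamma Z+ib\gamma,\qquad Z(0)=A .
\end{equation}

Introduce $\theta=\int_0^t\gamma\,ds$. Up to sign, $\theta/2$ is the
angle of $R$ relative to the frame $(\ve,\vn)$. Solving \eqref{Zode} and
integrating by parts in time, we find
\begin{equation}\label{Z}
Z=Ae^{-at-i\theta}+be^{-at}(1-e^{-i\theta})
+ab\int_0^te^{-a(t-s)}\big(1-e^{-i(\theta(t)-\theta(s))}\big)ds .
\end{equation}
Thus $f=-F[\theta]$, with $F$ as in \eqref{model} and
\[
G[\theta]=be^{-at}\sin\theta
+ab\int_0^te^{-a(t-s)}\sin\big(\theta(t)-\theta(s)\big)ds .
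\]
Because $e^{-at}+a\int_0^te^{-a(t-s)}ds=1$, we have at each $y$
\begin{equation}\label{G}
\begin{gathered}
|G[\theta]|\le b,\qquad
|G[\theta](t)|\le b|\theta(t)|+ab\int_0^t|\theta|\,ds,\\
|G[\theta](t)-G[\tilde\theta](t)|
\le2b\sup_{s\le t}|\theta(s)-\tilde\theta(s)| .
\end{gathered}
\end{equation}

In the momentum equation the normal stresses and the convection term are
absorbed by the pressure. What remains is $u_t=\nabla\cdot((\gamma+f)S)$.
Let $q=\int_0^t(\gamma+f)\,ds$ be the time integral of the total shear
stress. Then
\begin{equation}\label{u}
u=\nabla\cdot(qS),
\end{equation}
that is, $v=q_y$ on the torus and $v=q_y+2q/y$ in the plane. In both
cases
\begin{equation}\label{Lq}
\gamma=\cL q,\qquad \Delta(qS)=(\cL q)S .
\end{equation}
It follows that $q_t-\cL q=f$ and that $h=\theta-q$ satisfies $h_t=-f$.
This is \eqref{model}.

A positive function $\Theta$ on $[1,\infty)$ will be called
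\emph{admissible} if $\Theta(p)/p$ is nondecreasing and $\Theta(p)/p^2$
is nonincreasing. A symmetric tensor field $\tau_0\in L^2$ is a
\emph{static stress of class $\Theta$} if there are a function $P_0$ and
a constant $C$ such that the total stress $\sigma_0=\tau_0-P_0I$
satisfies
\begin{equation}\label{static}
\nabla\cdot\sigma_0=0,\qquad
\|\sigma_0\|_{L^p}\le C\Theta(p)\quad\text{for }2\le p<\infty .
\end{equation}
For such a stress the \emph{state of rest} $(u,\tau)=(0,e^{-at}\tau_0)$
is a weak solution. Our results are the following.

\begin{thm}\label{thm1}
Let $\Omega$ be $\RR^2$, $\TT^2$ or $\TT^3$, and let $\Theta$ be
admissible with
\begin{equation}\label{conv}
\int_1^\infty\frac{dp}{\Theta(p)}<\infty .
\end{equation}
There is a positive semidefinite static stress $\tau_*$ of class
$\Theta$, with $\|\tau_*\|_{L^p}\le C\Theta(p)$ for $2\le p<\infty$,
which has the following property. For all $\mu>0$, $a,b\ge0$, $\kappa>0$
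and $t_0\ge0$, system \eqref{ob} with data $(0,\kappa\tau_*)$ has a
global weak solution such that $u\equiv0$ on $[0,t_0]$, but
$u\not\equiv0$ on $[0,t_1]$ for every $t_1>t_0$. This solution satisfies
\eqref{en} with equality, and
\begin{equation}\label{reg}
u\in L^\infty((0,T)\times\Omega),\quad
\nabla u\in L^r(0,T;L^p),\quad \tau\in C([0,T];L^p)
\end{equation}
for all $T>0$ and $2\le p,r<\infty$. In the plane, $\tau_*$ is compactly
supported and smooth away from the unit circle. On the torus it is smooth
away from $\{x_2=1\}$.
\end{thm}

\begin{thm}\label{thm2}
Let $\Omega$ be $\RR^d$ or $\TT^d$, $d=2,3$, and let $\Theta$ be
admissible with $\int_1^\infty dp/\Theta(p)=\infty$. If $\tau_0$ is a
static stress of class $\Theta$, then the state of rest is the only weak
solution of \eqref{ob} with data $(0,\tau_0)$.
\end{thm}

\begin{rem}
Varying $t_0$ gives a continuum of solutions with the same data, and
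$\kappa$ may be arbitrarily small. The function
$\Theta(p)=p(\beta+\log p)^\beta$, $\beta>0$, is admissible. Uniqueness
holds for $\beta\le1$ and fails for $\beta>1$. In the latter case the
stress that we construct grows at most like
$|\log\varrho|\,(\log|\log\varrho|)^\beta$ at small distance $\varrho$
from its singular set. By \eqref{reg}, no condition
$\nabla u,\tau\in L^r_tL^p_x$ with finite exponents $p,r\ge2$ restores
uniqueness.
\end{rem}

\begin{rem}
Theorem \ref{thm2} concerns states of rest. We do not decide whether weak
solutions are unique for every bounded initial stress, nor whether smooth
planar solutions stay smooth for all time.
\end{rem}

\section{Structural Properties of the Model}

The first two lemmas of this section concern laminar flows and are used
for Theorem \ref{thm1}. The last two prepare the proof of Theorem
\ref{thm2}.

By \eqref{Lq}, the equation for $q$ says that $qS$ solves the heat
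equation on $\Omega$ with source $-FS$. We always understand it in this
sense. It is essential below that the resulting kernel is positive.

\begin{lem}\label{lemK}
One has $e^{t\Delta}(\varphi S)=\big(\int K(t,y,y')\varphi(y')\,dy'\big)S$,
where $K\ge0$ and $\int K(t,y,y')\,dy'\le1$. There are absolute constants
$C_0,c_0>0$ such that, for $0<t\le1$ and $y'\in[1,2]$,
\begin{equation}\label{K}
\begin{aligned}
K(t,y,y')&\le C_0t^{-1/2}&&\text{for all }y,\\
K(t,y,y')&\ge c_0t^{-1/2}&&\text{if }y\in[1,2],\ |y-y'|^2\le t .
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
On the torus $K$ is the periodic one-dimensional heat kernel. In the
plane the entries of $S$ are angular harmonics of order two, and
integration over the angle gives
\[
K(t,y,y')=\frac{y'}{2t}\,e^{-(y-y')^2/4t}\,e^{-\zeta}I_2(\zeta),
\qquad\zeta=\frac{yy'}{2t},
\]
where $I_j$ is the modified Bessel function. The radial heat kernel is
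the same expression with $I_0$, and $0\le I_2\le I_0$. This gives the
first two properties. Moreover
$e^{-\zeta}I_2(\zeta)\le C\min(1,\zeta^{-1/2})$, and
$e^{-\zeta}I_2(\zeta)\ge c\zeta^{-1/2}$ for $\zeta\ge1/2$. These bounds
prove \eqref{K} for $y\ge1/2$. For $y<1/2$ they give
$K\le Ct^{-1}e^{-1/(16t)}\le C$.
\end{proof}

We can now write \eqref{model} as
\begin{equation}\label{mild}
\theta=h+q,\qquad h=\int_0^tF[\theta]\,ds,\qquad q=-\cK F[\theta],
\end{equation}
where $\cK F(t,y)=\int_0^t\int K(t-s,y,y')F(s,y')\,dy'ds$. The next lemma
justifies the derivation of section 2 for unbounded $A$.

\begin{lem}\label{lemW}
Let $(h,q)$ solve \eqref{mild}, with $A\in L^p(\Omega)$ and
$F[\theta]\in L^\infty(0,T;L^p(\Omega))$ for all $T>0$ and
$2\le p<\infty$. Then \eqref{ansatz}, \eqref{Z} and \eqref{u} define a
weak solution with data $(0,2A\,\ve\otimes\ve)$. It satisfies
\eqref{reg}, equality in \eqref{en}, and $2D=\theta_tS$.
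\end{lem}

\begin{proof}
Since $(\partial_t-\Delta)(qS)=fS$ with zero data, the heat kernel bounds
give $u\in C([0,T];L^2\cap L^\infty)$ and $u(0)=0$. Maximal regularity
gives $\partial_t(qS),\nabla^2(qS)\in L^r(0,T;L^p)$. The field $u=v\ve$
is divergence free, and $\theta_t=F+q_t=\cL q=\gamma$. In particular
$\theta\in C([0,T];L^p)$, so $\tau\in C([0,T];L^p)$ by \eqref{Z} and
dominated convergence. For almost every $y$, the function $Z$ is
absolutely continuous in $t$ and solves \eqref{Zode}. The last identity
in \eqref{frame} holds in distributions, by integration by parts along
the streamlines; note that $|\omega|\le|\nabla u|$. This proves the
stress equation.

Next, $u_t-\Delta u=\nabla\cdot(fS)$, and
\[
\tau-fS-u\otimes u=g_1(t,y)\,\ve\otimes\ve+g_2(t,y)\,\vn\otimes\vn
\]
for some $g_1,g_2$. We check that this tensor is orthogonal to
$\nabla\varphi$ for every divergence free test field $\varphi$. On the
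torus this follows from
$\partial_2\varphi_2=-\sum_{j\ne2}\partial_j\varphi_j$. In the plane the
pointwise product is $(g_2-g_1)\partial_y(\varphi\cdot\vn)$, and
$\varphi\cdot\vn$ has mean zero on each circle $|x|=y$. So the momentum
equation holds. Finally, $u$ is bounded and $u_t\in L^2(0,T;H^{-1})$.
Hence $u$ is an admissible test function, which gives equality in
\eqref{en}.
\end{proof}

We turn to general weak solutions. Their flow maps need not belong to any
Sobolev space, so we shall modify the Lagrangian velocity on a small set.
The tool is a Whitney-type extension, in the spirit of the truncation of
Acerbi and Fusco \cite{AF} and of Haj{\l}asz's pointwise description of
Sobolev functions \cite{Ha}. Let $\cM$ be the centred maximal operator.
Functions on $\TT^d$ are regarded as periodic functions on $\RR^d$.

\begin{lem}\label{lemE}
Let $\Sigma\subset\Omega$ and $U:\Sigma\to\RR^d$ be measurable, let
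$0\le k\in L^2(\Omega)$, and assume that
\begin{equation}\label{haj}
|U(\alpha)-U(\alpha')|\le|\alpha-\alpha'|\,\big(k(\alpha)+k(\alpha')\big),
\qquad\alpha,\alpha'\in\Sigma .
\end{equation}
Then there are $\Sigma'\subset\Sigma$ and
$\tilde U\in H^1_{\rm loc}(\Omega)$ such that
\[
\tilde U=U\ \text{on }\Sigma',\qquad
|\Omega\setminus\Sigma'|\le C|\Omega\setminus\Sigma|,\qquad
\|\nabla\tilde U\|\le C\|k\|,
\]
where $C$ depends only on $d$.
\end{lem}

\begin{proof}
The open set $O=\{\cM1_{\Sigma^c}>1/2\}$ contains almost all of
$\Sigma^c$, and $|O|\le C|\Sigma^c|$. Put $\Sigma'=\Sigma\setminus O$. If
$O=\Omega$, take $\tilde U=0$. Otherwise let
$r(\alpha)={\rm dist}(\alpha,O^c)$. For $\alpha\in\Sigma'$, let
$\nu_\alpha$ be the Dirac mass at $\alpha$. For $\alpha\in O$, let
$\nu_\alpha$ be the probability measure with density proportional to
\[
\psi_\alpha(\xi)=\big(3r(\alpha)-|\xi-\alpha|\big)_+1_\Sigma(\xi).
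\]
The set $\Sigma$ fills at least half of the ball of radius $r(\alpha)$
around a point of $O^c$ nearest to $\alpha$. Hence
$\int\psi_\alpha\ge c\,r(\alpha)^{d+1}$, and
$\int k\,d\nu_\alpha\le C\cM k(\alpha)$ for almost every $\alpha$. Define
$\tilde U(\alpha)=\int U\,d\nu_\alpha$. We claim that, outside a null
set,
\begin{equation}\label{haj2}
|\tilde U(\alpha)-\tilde U(\alpha')|
\le C|\alpha-\alpha'|\,\big(\cM k(\alpha)+\cM k(\alpha')\big).
\end{equation}

Suppose that $r:=r(\alpha)\ge r(\alpha')$. If $|\alpha-\alpha'|\ge r/2$,
we obtain \eqref{haj2} by integrating \eqref{haj} against
$\nu_\alpha\otimes\nu_{\alpha'}$. If $|\alpha-\alpha'|<r/2$, then
$r(\alpha')\ge r/2$ and
$|\psi_\alpha-\psi_{\alpha'}|\le4|\alpha-\alpha'|$. The densities of
$\nu_\alpha$ and $\nu_{\alpha'}$ therefore differ by at most
$C|\alpha-\alpha'|r^{-d-1}$, and both vanish outside
$\Sigma\cap B(\alpha,4r)$. Thus, by \eqref{haj},
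\[
|\tilde U(\alpha)-\tilde U(\alpha')|
\le\frac{C|\alpha-\alpha'|}{r^{d+1}}
\int_{\Sigma\cap B(\alpha,4r)}|U-\tilde U(\alpha)|\,d\xi
\le C|\alpha-\alpha'|\,\cM k(\alpha).
\]
This proves \eqref{haj2}. The difference quotients of $\tilde U$ are then
bounded in $L^2$ by $C\|\cM k\|\le C\|k\|$, and the lemma follows.
\end{proof}

The following estimate says that a static stress does work only to the
extent that the fluid has already been rotated or strained.

\begin{lem}\label{lemP}
Let $\tau_0$ be a static stress of class $\Theta$ and let $(u,\tau)$ be a
weak solution with $\tau(0)=\tau_0$. Set
$\Gamma(t)=\int_0^t\|\nabla u\|\,ds$. For almost every $t$ and all
$3\le p<\infty$,
\begin{equation}\label{power}
\Big|\int_\Omega\tau:\nabla u\,dx\Big|
\le C\|\nabla u\|\big(\|\sigma_0\|_{L^p}\Gamma^{1-2/p}+b\Gamma\big),
\end{equation}
where $C$ depends only on $d$.
\end{lem}

\begin{proof}
We use two results of DiPerna and Lions \cite{DL} on divergence free
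fields $u\in L^2(0,T;H^1)$. First, there are measure preserving maps
$X(t,\cdot)$ such that $X(\cdot,\alpha)$ is an integral curve of $u$
starting at $\alpha$, for almost every $\alpha$. Second, for
$\tau\in L^\infty(0,T;L^2)$, the commutator of $u\cdot\nabla$ with a
mollifier, applied to $\tau$, tends to zero in $L^1$. We may therefore
mollify the stress equation, integrate it along $X$, and pass to the
limit. This shows that \eqref{split} holds almost everywhere. The last
term of \eqref{split} has $L^2$ norm at most $2b\Gamma$. Since
${\rm tr}\nabla u=0$, it remains to estimate
\begin{equation}\label{Pi}
\Pi=\int_\Omega\sigma_0:R^T(\nabla u\circ X)R\,d\alpha .
\end{equation}

We follow pairs of trajectories, as Crippa and De Lellis do in \cite{CD}.
Recall that, outside a null set,
\[
|u(x)-u(x')|\le C_d|x-x'|\big(\cM|\nabla u|(x)+\cM|\nabla u|(x')\big),
\]
where we may take $C_d\ge1$. Put
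\[
k=C_d(\cM|\nabla u|)\circ X,\qquad g=\int_0^tk\,ds .
\]
Then $\|k\|\le C\|\nabla u\|$, $\|g\|\le C\Gamma$ and $|R-I|\le g$.

Fix $t$ and let $\Sigma=\{g(t,\cdot)\le1\}$, with a null set removed. For
$\alpha,\alpha'\in\Sigma$, Gronwall's inequality gives
$|X(s,\alpha)-X(s,\alpha')|\le e^2|\alpha-\alpha'|$ for $s\le t$. Hence
$U=u(t,X(t,\cdot))$ satisfies \eqref{haj} with $e^2k$ in place of $k$.
Moreover, for each $r\le1$ the map $X(t,\cdot)-{\rm id}$ is
$2e^2r$-Lipschitz on $\Sigma\cap\{g\le r\}$. Letting $r$ run through the
rationals, we see that the approximate differential of $X$ satisfies
$|\nabla X-I|\le Cg$ almost everywhere on $\Sigma$.

Take $\Sigma'$ and $\tilde U$ from Lemma \ref{lemE}. On each set
$\Sigma'\cap\{k\le j\}$, the function $\tilde U$ is the composition of
Lipschitz restrictions of $u$ and $X$. Preimages of null sets under $X$
are null. So the chain rule gives
$\nabla\tilde U=(\nabla u\circ X)\nabla X$ almost everywhere on
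$\Sigma'$. Let $\chi=g$ on $\Sigma'$ and $\chi=1$ elsewhere. We have
shown that
\[
|R^T(\nabla u\circ X)R-\nabla\tilde U|\le C\chi\,(k+|\nabla\tilde U|)
\quad\text{a.e. in }\Omega .
\]
Here $0\le\chi\le1$, and $\|\chi\|\le C\Gamma$ because
$|\Omega\setminus\Sigma'|\le C\|g\|^2$.

Now $\sigma_0\in L^2$ is divergence free, so
$\int\sigma_0:\nabla\tilde U\,d\alpha=0$. Subtracting this from
\eqref{Pi} and using H\"older's inequality, we obtain
\[
|\Pi|\le C\|\nabla u\|\,\|\sigma_0\|_{L^p}\|\chi\|_{L^{2p/(p-2)}}
\le C\|\nabla u\|\,\|\sigma_0\|_{L^p}\|\chi\|^{1-2/p}.
\]
This proves \eqref{power}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

It is enough to treat $t_0=0$. For $t_0>0$ one follows the state of rest
up to time $t_0$ and then uses the solution for the amplitude
$\kappa e^{-at_0}$.

In this section $C$ and $c$ are positive absolute constants. We also use
a large absolute constant $M\ge16$, on which finitely many lower bounds
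will be imposed, and we put $\delta=M^{-7}$. The symbols $o(\cdot)$ and
$O(\cdot)$ refer to the limit $n\to\infty$ with $M,\Theta,\kappa,a,b$
fixed. They are uniform in the index $\ell$ of the approximation. There
are five steps.

\bigskip
\textbf{Step 1. The Initial Stress and the Approximate Solutions.}
\bigskip

For $n\ge1$ set
\[
L_n=M^n,\quad m_n=e^{-L_n},\quad A_n=\kappa\Theta(L_n),\quad
Y_n=[1+2m_n,1+3m_n].
\]
We call $Y_n$ the $n$-th layer. Let $Y_n'$ be the open interval with the
same centre and with length $m_n+e^{-L_n^3}$. These intervals are
disjoint and lie in $(1,2)$. Choose $\chi_n\in C_c^\infty(Y_n')$ with
$0\le\chi_n\le1$ and $\chi_n=1$ on $Y_n$, and define
\[
A=\sum_{n\ge1}A_n\chi_n,\qquad \kappa\tau_*=2A\,\ve\otimes\ve .
\]
The field $\tau_*$ does not depend on $\kappa,\mu,a,b$. Admissibility and
\eqref{conv} give
\begin{equation}\label{An}
M\le\frac{A_{n+1}}{A_n}\le M^2,\qquad A_n=O(L_n^2),\qquad
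\overline T_n:=4\sum_{k\ge n}\frac{L_{k+1}}{A_k}=o(1).
\end{equation}
For the last assertion, note that
$L_k/\Theta(L_k)\le2\int_{L_{k-1}}^{L_k}dp/\Theta$. Admissibility also
gives
\[
\|A\|_{L^p}\le C\sum_nA_ne^{-L_n/p}
\le C\kappa\Theta(p)\sum_n\Big(\frac{L_n}p+\frac{L_n^2}{p^2}\Big)e^{-L_n/p}
\le C\kappa\Theta(p).
\]
On the torus $\nabla\cdot\tau_*=0$. In the plane
$\nabla\cdot(\kappa\tau_*)=\nabla P_0$, where
$P_0=\int_y^\infty2A(y')\,dy'/y'$ is bounded and compactly supported. So
$\tau_*$ is a static stress of class $\Theta$, with the stated support
and smoothness.

For large $\ell$ we discard the layers beyond $Y_\ell$ and move $Y_\ell$
by hand. Precisely, we solve \eqref{mild} with $F$ replaced by
\[
F^\ell[\theta]=
\begin{cases}
\big(\sum_{k\le\ell}A_k\chi_k\big)e^{-at}\sin\theta-G[\theta],
 & y\notin Y_\ell,\\
A_\ell\,1_{\{t<1/A_\ell\}}, & y\in Y_\ell .
\end{cases}
\]
By \eqref{G} and Lemma \ref{lemK}, this is a globally Lipschitz Volterra
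equation in the space of bounded, square integrable functions. Picard
iteration gives a global solution $(h^\ell,q^\ell)$. We drop the index
$\ell$ from $h,q,\theta,F$ until Step 5.

Fix $t_*\in(0,1]$ so small that
\[
e^{-at_*}\ge\tfrac12,\qquad
2C_0\sqrt{t_*}\int_1^2A\,dy+bt_*\le\delta .
\]
Until Step 5 all times lie in $[0,t_*]$. Since $|F|\le A+b$, Lemma
\ref{lemK} shows that
\begin{equation}\label{Qsmall}
Q(t):=\sup_y|q(t,y)|\le\delta .
\end{equation}

\bigskip
\textbf{Step 2. The Flip of a Layer.}
\bigskip

Let $\rho(t)=\int_0^te^{-as}ds$, so that $\frac12\le\rho'\le1$. Take
$n_0$, independent of $\ell$, so large that
\[
\overline T_{n_0}\le t_*,\qquad A_{n_0}\ge\max(1,\,2a,\,4b/\delta).
\]
It will be enlarged finitely many times. On $Y_k$, $n_0\le k<\ell$, we
have by \eqref{G} and \eqref{Qsmall}
\[
|h_t-A_k\rho'\sin h|\le2\delta A_k\rho' .
\]
This has two consequences. Since $\sin4<-2\delta$,
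\begin{equation}\label{trap}
|h|\le4\quad\text{on }Y_k .
\end{equation}
Since $\sin x-2\delta\ge x/2$ for $8\delta\le x\le1$, we also have, for
$y\in Y_k$, $\varsigma=\pm1$ and $t\ge t'$,
\begin{equation}\label{escape}
\varsigma h(t',y)\ge M^{-6}\ \Longrightarrow\
\varsigma h(t,y)\ge\min\big(1,M^{-6}e^{A_k(\rho(t)-\rho(t'))/2}\big).
\end{equation}

We say that $Y_k$ \emph{flips at time $T_k$ with sign $\varsigma_k$} if,
for all $y\in Y_k$,
\begin{equation}\label{flip}
\begin{aligned}
|h(t,y)|&\le M^{10}e^{A_k(\rho(t)-\rho(T_k))}&&\text{for }0\le t\le T_k,\\
\varsigma_kh(t,y)&\ge1&&\text{for }T_k\le t\le t_* .
\end{aligned}
\end{equation}
On $Y_\ell$ we have $h=\min(A_\ell t,1)$. So this layer satisfies
\eqref{trap} and flips at time $T_\ell=1/A_\ell$. We shall prove by
downward induction that each $Y_k$, $n_0\le k<\ell$, flips at a time
$T_k$ with
\begin{equation}\label{delay}
0\le\rho(T_k)-\rho(T_{k+1})\le\frac{2L_{k+1}}{A_k}.
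\end{equation}
Summing these inequalities gives
$\rho(T_k)\le\overline T_k/2\le\rho(\overline T_k)$, that is,
\begin{equation}\label{Tbar}
T_k\le\overline T_k\le t_* .
\end{equation}

Let $n_0\le n<\ell$ and assume the assertion for all $k>n$. Write
\[
\lambda=A_n,\quad T=T_{n+1},\quad\varsigma=\varsigma_{n+1},\quad
\varepsilon=m_{n+1}\lambda^{1/2}.
\]
The number $\varepsilon$ will be the size of the push which $Y_{n+1}$
gives to $Y_n$. To measure it we use a weight adapted to the growth rate
on $Y_n$:
\[
E(t)=e^{\lambda(\rho(t)-\rho(T))},\qquad
w=\frac{\lambda\rho'}E,\qquad
[\varphi]=\int_0^{t_*}w(t)|\varphi(t)|\,dt .
\]
Since $\lambda/2\le-w'/w=a+\lambda\rho'\le2\lambda$, Fubini's theorem
gives
\begin{equation}\label{young}
\Big[\int_0^t\varphi\,ds\Big]\le\frac2\lambda[\varphi],\qquad
\Big[\int_0^t\frac{\varphi(s)\,ds}{\sqrt{t-s}}\Big]
\le\frac C{\sqrt\lambda}[\varphi].
\end{equation}
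In particular, by \eqref{G},
\begin{equation}\label{Gw}
[G]\le2b[\theta].
\end{equation}
This holds at each $y$, and also after taking suprema over a set of $y$
inside the brackets.

\bigskip
\textbf{Step 3. Upper Bound for the Parabolic Variable.}
\bigskip

For a measurable set $Y$, put $q_Y=-\cK(1_YF)$ and $Q_Y=\sup_y|q_Y|$. If
$Y\subset[1,2]$, then \eqref{K} and \eqref{young} give
\begin{equation}\label{QY}
[Q_Y]\le C\lambda^{-1/2}\int_Y[F(\cdot,y')]\,dy' .
\end{equation}
We split the range of $y$ into four parts.

\emph{The region of low tension.} Let $Y_{\rm low}$ be the complement of
$\bigcup_{k=n}^\ell Y_k'$, and let $H(t)=\sup_{Y_{\rm low}}|\theta|$. In
this region $\sum_{k\le\ell}A_k\chi_k\le\lambda/M$. By \eqref{young} and
\eqref{Gw},
\[
[H]\le[Q]+\frac2\lambda\Big(\frac\lambda M+2b\Big)[H],
\]
so $[H]\le2[Q]$. We estimate the first term of $F$ by \eqref{K}, and the
term $G$ by $\int K\,dy'\le1$. The result is
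\begin{equation}\label{low}
[Q_{Y_{\rm low}}]\le
\Big(\frac C{\sqrt\lambda}\int_1^2A\,dy+\frac{4b}\lambda\Big)[H]
=o(1)[Q].
\end{equation}

\emph{The edges.} Let
$Y_{\rm edge}=\bigcup_{k=n}^\ell(Y_k'\setminus Y_k)$. We have
$|F|\le A+b$ and $[1]\le1/E(0)\le e^\lambda$. Since
$\lambda+L_{n+1}=O(L_n^2)$,
\begin{equation}\label{edge}
[Q_{Y_{\rm edge}}]\le Ce^\lambda\sum_{k\ge n}(A_k+b)e^{-L_k^3}
=o(\varepsilon).
\end{equation}

\emph{The layer $Y_n$.} Fix $y\in Y_n$ and let $\bar h=\sup_t|h|/E$. From
$|h_t|\le\lambda\rho'(|h|+Q)+|G|$ we get
\[
\bar h\le[Q]+\int_0^{t_*}\frac{|G|}E\,dt .
\]
On the other hand, $1/E\le2w/\lambda$ and
$[\theta]\le[Q]+\lambda t_*\bar h$. So \eqref{Gw} gives
\[
\int_0^{t_*}\frac{|G|}E\,dt\le\frac{4b}\lambda[\theta]
\le\delta[Q]+4\delta\bar h .
\]
Combining the two inequalities, we obtain on $Y_n$
\begin{equation}\label{hn}
|h(t,y)|\le2[Q]E(t),\qquad\int_0^{t_*}\frac{|G|}E\,dt\le9\delta[Q].
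\end{equation}
It follows that $[F]\le(\lambda+2b)[\theta]\le C\lambda^2[Q]$ there, and
\begin{equation}\label{self}
[Q_{Y_n}]\le Cm_n\lambda^{3/2}[Q]=o(1)[Q].
\end{equation}

\emph{The layers which have flipped.} Let $y\in Y_k$, $n<k\le\ell$. We
use \eqref{trap}, \eqref{flip}, the bound $A_k\ge M\lambda$ and the
variable $x=\lambda(\rho(T_k)-\rho(t))$. This gives
\begin{equation}\label{early}
\int_0^{T_k}w|h|\,dt\le\frac\eta{E(T_k)},\qquad
\eta:=\int_0^\infty e^x\min(4,M^{10}e^{-Mx})\,dx .
\end{equation}
Splitting the last integral at $x=10M^{-1}\log M$ shows that
$\eta\le CM^{-1}\log M$, so we may assume $\eta\le1$. Since
$\int_{T_k}^{t_*}w\,dt\le1/E(T_k)$, we get $[h]\le5/E(T_k)$. For $k<\ell$
we have $[F]\le(A_k+2b)[\theta]$, and therefore
\begin{equation}\label{Fk}
[F]\le2A_k\Big(\frac5{E(T_k)}+[Q]\Big)\quad\text{on }Y_k .
\end{equation}
This also holds for $k=\ell$, where
$[F]\le A_\ell/E(0)\le eA_\ell/E(T_\ell)$.

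For $k\ge n+2$, \eqref{delay} and \eqref{An} give
\[
\log\frac1{E(T_k)}\le2A_n\sum_{j=n+1}^{k-1}\frac{L_{j+1}}{A_j}
\le\frac{2L_k}{M-1}\le\frac{L_k}2 .
\]
Hence, by \eqref{QY} and \eqref{Fk},
\begin{equation}\label{deep}
\sum_{k=n+2}^\ell[Q_{Y_k}]
\le C\sum_{k\ge n+2}A_k\big(e^{-L_k/2}+m_k[Q]\big)
=o(\varepsilon)+o(1)[Q].
\end{equation}
For $k=n+1$ we have $E(T_k)=1$ and $A_k\le M^2\lambda$, so that
\begin{equation}\label{main}
[Q_{Y_{n+1}}]\le CM^2\varepsilon+o(1)[Q].
\end{equation}

We now add \eqref{low}, \eqref{edge}, \eqref{self}, \eqref{deep} and
\eqref{main}. The quantity $[Q]$ is finite by \eqref{Qsmall}, so the
terms $o(1)[Q]$ can be absorbed. Taking first $M$ and then $n_0$ large,
we arrive at
\begin{equation}\label{upper}
[Q]\le\tfrac12M^3\varepsilon,\qquad
\Big[\sup_y|q-q_{Y_{n+1}}|\Big]=o(\varepsilon).
\end{equation}

\bigskip
\textbf{Step 4. Each Layer Flips the Next One.}
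\bigskip

Define $t'$ and $T_n$ by
\[
\varepsilon E(t')=M^{-5},\qquad\varepsilon E(T_n)=M^7 .
\]
Since $\log(1/\varepsilon)=(1+o(1))L_{n+1}$, the required values of
$\lambda(\rho-\rho(T))$ lie between $1$ and $2L_{n+1}$ when $n_0$ is
large. The summation which gave \eqref{Tbar} shows that they are attained
in $[0,\overline T_n]$. Thus $T+1/\lambda\le t'\le T_n\le t_*$, and
\eqref{delay} holds for $k=n$.

We first bound the push from below. For $y\in Y_n$ and $y'\in Y_{n+1}$,
let
\[
\Psi(s)=\int_0^{t'-s}K(r,y,y')\,w(s+r)\,dr,\qquad0\le s\le t' .
\]
Recall that $F=h_t$ and $h(0)=0$, and note that $\Psi(t')=0$. By Fubini's
theorem and an integration by parts,
\begin{equation}\label{dual}
-\varsigma\int_0^{t'}w\,q_{Y_{n+1}}(t,y)\,dt
=\int_{Y_{n+1}}\int_0^{t'}\varsigma h(s,y')\,\big(-\Psi'(s)\big)\,ds\,dy' .
\end{equation}
Because $K\ge0$,
\[
-\Psi'(s)=K(t'-s,y,y')w(t')+\int_0^{t'-s}K(r,y,y')|w'(s+r)|\,dr\ge0 .
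\]
For $s\le T$ we have $t'-s\ge1/\lambda$, and \eqref{K} gives
$-\Psi'(s)\le C\lambda^{1/2}w(s)$. By \eqref{early}, the interval $[0,T]$
contributes at most $C\eta\lambda^{1/2}$ in absolute value to the inner
integral in \eqref{dual}. On $[T,t']$ we have $\varsigma h\ge1$, so this
interval contributes at least
\[
\Psi(T)\ge\int_{1/(2\lambda)}^{1/\lambda}c_0r^{-1/2}\,\frac\lambda{2e}\,dr
\ge c\lambda^{1/2}.
\]
Here we used \eqref{K} and $|y-y'|^2\le9m_n^2\le1/(2\lambda)$, which
holds for $n_0$ large. We take $M$ so large that $C\eta\le c/2$. Together
with \eqref{upper}, this yields an absolute constant $c_1>0$ such that,
for $n_0$ large,
\begin{equation}\label{push}
-\varsigma\int_0^{t'}w(t)\,q(t,y)\,dt\ge c_1\varepsilon,\qquad y\in Y_n .
\end{equation}

On $Y_n$ the equation for $h$ gives the identity
\[
\frac{h(t',y)}{E(t')}=\int_0^{t'}
\Big(wq+w(\sin\theta-\theta)-\frac GE\Big)dt .
\]
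By \eqref{hn} and \eqref{upper},
\begin{equation}\label{hup}
|h(t,y)|\le M^3\varepsilon E(t)=M^{10}e^{A_n(\rho(t)-\rho(T_n))}.
\end{equation}
We have $|\sin\theta-\theta|\le|h|^3+Q^3$ and $wE^3=EE'$. Therefore
\eqref{Qsmall}, \eqref{hn} and \eqref{hup} imply
\[
\int_0^{t'}\Big(w|\sin\theta-\theta|+\frac{|G|}E\Big)dt
\le\tfrac12M^9\varepsilon^3E(t')^2+(\delta^2+9\delta)[Q]
\le\frac\varepsilon M .
\]
If $M\ge2/c_1$, we conclude from \eqref{push} that
\[
-\varsigma h(t',y)\ge\frac\varepsilon ME(t')=M^{-6},\qquad y\in Y_n .
\]
Since $E(T_n)/E(t')=M^{12}$, \eqref{escape} gives $-\varsigma h\ge1$ on
$[T_n,t_*]\times Y_n$. In view of \eqref{hup}, the layer $Y_n$ flips at
time $T_n$ with sign $-\varsigma$. This closes the induction. By
\eqref{Tbar} and \eqref{Qsmall}, we have proved that
\begin{equation}\label{nontriv}
|\theta^\ell(\overline T_n,y)|\ge\tfrac12
\qquad\text{for }y\in Y_n,\quad n_0\le n\le\ell .
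\end{equation}

\bigskip
\textbf{Step 5. Passage to the Limit.}
\bigskip

We now work on an arbitrary finite time interval. For $2\le p<\infty$,
\eqref{G} and the $L^p$ contractivity of the heat semigroup give
\[
\|F^\ell(t)\|_{L^p}\le\|A\|_{L^p}+2b\sup_{s\le t}\|\theta^\ell(s)\|_{L^p}
\le\|A\|_{L^p}+4b\int_0^t\|F^\ell\|_{L^p}\,ds ,
\]
where in the first inequality Minkowski's inequality is applied to the
formula defining $G$. Hence
$\|F^\ell(t)\|_{L^p}\le e^{4bt}\|A\|_{L^p}$. Taking $p=4$, we see that
the solutions $q^\ell S$ of the heat equation are uniformly bounded and
uniformly H\"older continuous in $(t,x)$ on finite time intervals. A
subsequence converges locally uniformly on $[0,\infty)\times\Omega$ to a
limit $qS$.

Fix $y$, with $y>0$ in the planar case. For all large $\ell$, the
function $h^\ell(\cdot,y)$ solves
\[
h_t=F[h+q^\ell],\qquad h(0)=0,
\]
with the original functional $F$. At this $y$, the functional $F$ is
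Lipschitz with constant $A(y)+2b$. By Gronwall's inequality
$h^\ell(\cdot,y)$ converges locally uniformly in time to the solution $h$
of $h_t=F[h+q]$, $h(0)=0$. Thus $F^\ell[\theta^\ell]\to F[\theta]$
pointwise, where $\theta=h+q$. By the uniform bound, the convergence also
holds weakly in $L^2$ on finite time intervals, and $F[\theta]$ satisfies
the same $L^p$ bounds. Therefore $(h,q)$ solves \eqref{mild}.

Lemma \ref{lemW} now provides a global weak solution with data
$(0,\kappa\tau_*)$, which satisfies \eqref{reg} and the energy equality.
The bound \eqref{nontriv} passes to the limit for every $n\ge n_0$. Since
$2D=\theta_tS$ and $\theta(0)=0$, the velocity does not vanish
identically on $[0,\overline T_n]$. As $\overline T_n\to0$, Theorem
\ref{thm1} follows. \qed

\section{Proof of Theorem \ref{thm2}}

Let $(u,\tau)$ be a weak solution with data $(0,\tau_0)$, and let
$\Gamma$ be as in Lemma \ref{lemP}. Define
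\[
\Phi(r)=r\,\Theta(\log(1/r))\quad\text{for }0<r\le e^{-3},
\qquad\Phi(0)=0 .
\]
This function is nondecreasing, because $\Theta(p)/p^2$ and $p^2e^{-p}$
are nonincreasing for $p\ge2$. In this section $C$ may depend on $b$,
$\Theta$ and the constant in \eqref{static}.

Let $t_1$ be any time with $\Gamma(t_1)\le e^{-4}$. When $\Gamma>0$ we
choose $p=\log(1/\Gamma)$ in \eqref{power}, so that
$\Gamma^{1-2/p}=e^2\Gamma$. When $\Gamma=0$ the right side of
\eqref{power} vanishes. In both cases
\[
\Big|\int_\Omega\tau:\nabla u\,dx\Big|\le C\,\Gamma'\,\Phi(\Gamma)
\quad\text{for a.e. }t\le t_1 .
\]
The energy inequality \eqref{en} and Young's inequality then give
\[
\int_0^t(\Gamma')^2ds\le C\int_0^t\Phi(\Gamma)^2ds ,
\]
first for almost every $t\le t_1$ and then, by continuity, for every
$t\le t_1$. By the layer cake formula, the inequality on $[0,t_1]$
remains true if both integrands are multiplied by the same bounded,
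positive, nonincreasing function of $s$. We take
$\Phi(\Gamma(s)+\epsilon)^{-2}$ with $0<\epsilon<e^{-4}$, and obtain
\[
\int_0^{t_1}\frac{(\Gamma')^2}{\Phi(\Gamma+\epsilon)^2}\,ds\le Ct_1 .
\]
By the Cauchy--Schwarz inequality,
\[
\int_\epsilon^{\epsilon+\Gamma(t_1)}\frac{dr}{\Phi(r)}\le Ct_1 .
\]
But $\int_0^{e^{-3}}dr/\Phi(r)=\int_3^\infty dp/\Theta(p)=\infty$.
Letting $\epsilon\to0$, we find that $\Gamma(t_1)=0$.

So the continuous function $\Gamma$ takes no value in $(0,e^{-4}]$, and
it vanishes identically. Then $u=0$ by \eqref{en}, and the stress
equation gives $\tau=e^{-at}\tau_0$. \qed

\begin{thebibliography}{99}

\bibitem{AF} E. Acerbi and N. Fusco, \emph{Semicontinuity problems in the
calculus of variations}, Arch. Rational Mech. Anal. \textbf{86} (1984),
125--145.

\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo,
\emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes
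equations}, Ann. of Math. \textbf{196} (2022), 415--455.

\bibitem{An} G. Andrews, \emph{On the existence of solutions to the
equation $u_{tt}=u_{xxt}+\sigma(u_x)_x$}, J. Differential Equations
\textbf{35} (1980), 200--231.

\bibitem{BM} O. Bejaoui and M. Majdoub, \emph{Global weak solutions for
some Oldroyd models}, J. Differential Equations \textbf{254} (2013),
660--685.

\bibitem{CM} J.-Y. Chemin and N. Masmoudi, \emph{About lifespan of
regular solutions of equations related to viscoelastic fluids}, SIAM J.
Math. Anal. \textbf{33} (2001), 84--112.

\bibitem{CP} M. P. Coiculescu and S. Palasek, \emph{Non-uniqueness of
smooth solutions of the Navier--Stokes equations from critical data},
arXiv:2503.14699.

\bibitem{Co} P. Constantin, \emph{Lagrangian--Eulerian methods for
uniqueness in hydrodynamic systems}, Adv. Math. \textbf{278} (2015),
67--102.

\bibitem{CMZ} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Blow-up for the
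incompressible 3D-Euler equations with uniform
$C^{1,\frac12-\epsilon}\cap L^2$ force}, arXiv:2309.08495.

\bibitem{CD} G. Crippa and C. De Lellis, \emph{Estimates and regularity
results for the DiPerna--Lions flow}, J. Reine Angew. Math. \textbf{616}
(2008), 15--46.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential
equations, transport theory and Sobolev spaces}, Invent. Math.
\textbf{98} (1989), 511--547.

\bibitem{EM} T. M. Elgindi and N. Masmoudi, \emph{$L^\infty$
ill-posedness for a class of equations arising in hydrodynamics}, Arch.
Ration. Mech. Anal. \textbf{235} (2020), 1979--2025.

\bibitem{GS1} C. Guillop\'e and J.-C. Saut, \emph{Existence results for
the flow of viscoelastic fluids with a differential constitutive law},
Nonlinear Anal. \textbf{15} (1990), 849--869.

\bibitem{GS2} C. Guillop\'e and J.-C. Saut, \emph{Global existence and
one-dimensional nonlinear stability of shearing motions of viscoelastic
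fluids of Oldroyd type}, RAIRO Mod\'el. Math. Anal. Num\'er. \textbf{24}
(1990), 369--401.

\bibitem{Ha} P. Haj{\l}asz, \emph{Sobolev spaces on an arbitrary metric
space}, Potential Anal. \textbf{5} (1996), 403--415.

\bibitem{JRS} D. D. Joseph, M. Renardy and J.-C. Saut,
\emph{Hyperbolicity and change of type in the flow of viscoelastic
fluids}, Arch. Rational Mech. Anal. \textbf{87} (1985), 213--251.

\bibitem{Lei} Z. Lei, \emph{On 2D viscoelasticity with small strain},
Arch. Ration. Mech. Anal. \textbf{198} (2010), 13--37; arXiv:0904.1345.

\bibitem{LLZ} Z. Lei, C. Liu and Y. Zhou, \emph{Global existence for a 2D
incompressible viscoelastic model with small strain}, Commun. Math. Sci.
\textbf{5} (2007), 595--616.

\bibitem{LQZZ} H. Li, P. Qu, Z. Zeng and M. Zhang, \emph{Sharp
non-uniqueness for the hyper-viscous compressible 3D Oldroyd-type models:
Beyond the Lions exponent}, arXiv:2609.15073.

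\bibitem{LM} P.-L. Lions and N. Masmoudi, \emph{Global solutions for some
Oldroyd models of non-Newtonian flows}, Chinese Ann. Math. Ser. B
\textbf{21} (2000), 131--146.

\bibitem{MNP} D. S. Malkus, J. A. Nohel and B. J. Plohr, \emph{Analysis
of new phenomena in shear flow of non-Newtonian fluids}, SIAM J. Appl.
Math. \textbf{51} (1991), 899--929.

\bibitem{Pe} R. L. Pego, \emph{Phase transitions in one-dimensional
nonlinear viscoelasticity: admissibility and stability}, Arch. Rational
Mech. Anal. \textbf{97} (1987), 353--394.

\bibitem{WZZ} Y. Wang, S. Zhang and Z. Zhang, \emph{Global well-posedness
of strong solutions to the initial-boundary value problem for a
two-dimensional stress-diffusive Oldroyd-B model in the creeping flow
regime}, arXiv:2608.25333.

\bibitem{Yu} V. I. Yudovich, \emph{Uniqueness theorem for the basic
nonstationary problem in the dynamics of an ideal incompressible fluid},
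Math. Res. Lett. \textbf{2} (1995), 27--38.

\end{thebibliography}

\end{document}
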